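\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\EG}{\underline{E}G}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\id}{id}

\title{Finite-dimensionality of groups and finite generation of centers}
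\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a group acting properly and cocompactly on a complex with finite-dimensional rational homology has finite rational cohomological dimension. If the group is residually finite and the integral homology is finitely generated, then it even has a finite-dimensional classifying space for proper actions.

It follows that the center of every group with a finite classifying space is finitely generated. This includes the fundamental groups of all closed aspherical manifolds. We also obtain the central part of Burghelea's conjecture on the cyclic homology of group rings.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group, let $\EG$ be its classifying space for proper actions, and let $\cd_\Q G$ be its rational cohomological dimension. Injectivity theorems for assembly maps, such as those of Bunke--Kasprowski--Winges in $A$-theory \cite[Theorems~1.1, 1.3 and~1.4]{BKW21}, assume that $\EG$ has a finite-dimensional model. This kind of assumption is hard to verify. Even if $BG$ is finite and $g$ is central, it has been an open problem whether $\cd_\Q(G/\langle g\rangle)$ is finite. Such quotients occur in assembly maps as soon as infinite cyclic subgroups are involved, and also in the study of automorphisms of aspherical manifolds. We prove the following two results.

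\begin{theorem}\label{thm:main}
Let $X$ be a non-empty $G$-CW-complex and assume:
\begin{enumerate}
\item $X$ has finite stabilizers and finitely many orbits of cells;
\item $H_*(X;\Q)$ is finite-dimensional, with top degree $q$.
\end{enumerate}
Then $G$ is of type $\FP$ over $\Q$, and $\cd_\Q G\le \dim X-q$.

If in addition $G$ is residually finite and $H_*(X;\Z)$ is finitely generated, then $G$ is virtually of type $\FP$ and $\EG$ has a finite-dimensional model.
\end{theorem}

\begin{theorem}\label{thm:center}
Let $G$ be a group of type $\FP_\infty$ with $\cd_\Q G<\infty$, for example a group with a finite model for $BG$ or for $\EG$. Then the center $Z(G)$ is finitely generated. If $r$ is its rank, then $G/Z(G)$ is of type $\FP_\infty$ and
\[ \cd_\Q(G/Z(G))\le \cd_\Q G-r. \]
In particular, for every closed aspherical manifold $M$ the center of $\pi_1(M)$ is finitely generated, and the identity component of the space of self-maps of $M$ is weakly equivalent to a torus.
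\end{theorem}

The problem of finite generation of the center goes back to the work of Conner and Raymond on aspherical manifolds \cite{CR77} and to Bieri's work on cohomological dimension \cite{Bieri81}; see also \cite{HLLR21}. Groups acting on homotopy spheres and on more general homologically finite complexes were studied by Talelli \cite{Talelli99}, Mislin--Talelli \cite{MT00}, Adem--Smith \cite{AS01} and Petrosyan \cite{Petrosyan07}. The finite-dimensionality results known to us in this setting assume that the group belongs to a class built from actions on finite-dimensional contractible complexes, such as the hierarchy of Kropholler \cite{Kropholler93}. The first part of Theorem~\ref{thm:main} makes no assumption on the group. Its second part supplies the hypothesis of \cite[Theorem~1.3]{BKW21}.

Burghelea \cite{Burghelea85} conjectured that elements of infinite order do not contribute to the periodic cyclic homology of $\Q G$ if $BG$ is finite. See Eckmann \cite{Eckmann86} and Engel--Marcinkowski \cite{EM20} for known cases, and the latter for counterexamples when $BG$ is not finite. We write $C_G(g)$ for the centralizer of $g$.

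\begin{theorem}\label{thm:burghelea}
Suppose that $n:=\cd_\Q G$ is finite. If $g\in G$ has infinite order and $C_G(g)$ is of type $\FP_\infty$ over $\Q$, then
\[ \cd_\Q(C_G(g)/\langle g\rangle)\le n-1. \]
If all elements of infinite order have such centralizers, then the assembly map in cyclic homology
\[ H^G_j(\EG;\mathbf{HC}_\Q)\to HC_j(\Q G) \]
is bijective for $j\ge n$.
\end{theorem}

The first assertion applies to all central elements of a group with finite $BG$. It therefore proves the \emph{central part of Burghelea's conjecture}, which is one of the two hypotheses in the vanishing theorem for tautological classes of aspherical manifolds of Hebestreit--Land--L\"uck--Randal-Williams \cite{HLLR21}. Our methods also give the next two theorems.

\begin{theorem}\label{thm:duality}
Let $X\to M$ be a connected regular covering of a closed oriented $n$-manifold with deck group $G$. If $H_*(X;\Q)$ is finite-dimensional with top degree $q$, then $G$ is a Poincar\'e duality group of dimension $n-q$ over $\Q$.
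\end{theorem}

\begin{theorem}\label{thm:periodic}
Let $G$ be of type $\FP_\infty$. Suppose that there are $p\ge1$, $i_0\ge 0$ and $u\in H^p(G;\Z)$ such that $u\cup-\colon H^i(G;M)\to H^{i+p}(G;M)$ is bijective for all $i\ge i_0$ and all $\Z G$-modules $M$. Then $\cd_\Q G<\infty$. If $G$ is also residually finite and torsion-free, then $\cd G<\infty$.
\end{theorem}

Talelli's conjecture predicts that torsion-free groups with periodic cohomology have finite cohomological dimension. Theorem~\ref{thm:periodic} proves it for residually finite groups of type $\FP_\infty$. We do not know how to remove residual finiteness from the integral statements above. Nor do we prove Burghelea's conjecture for centralizers which are not of finite type.

The proofs compare an upper and a lower bound for the size of cycles. If $G$ is finitely generated, the \emph{length} of a simplex $(x_0,\dots,x_k)$ of the bar resolution is $\sum_i d(x_{i-1},x_i)$, where $d$ is the word metric. In Section~\ref{sec:heights} we show that the hypotheses of Theorem~\ref{thm:main} produce a resolution which in degree $k$ is carried by simplices of length $O(k)$. In Section~\ref{sec:short} we show that non-trivial rational classes need length of order $k\log k$.

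\begin{theorem}\label{thm:short}
Let $S$ be a finite symmetric generating set of $G$ with $1\in S$ and $|S|\ge3$. For all $k$ exceeding a bound which depends only on $|S|$, the following holds for every $\Q G$-module $M$. A class in $H_k(G;M)$ is zero if it is represented by a cycle whose simplices have length at most
\[ \frac{k\log k}{40\log|S|}. \]
\end{theorem}

The closest earlier work is the recent proof of the Bass trace conjecture and its $\ell^1$-version \cite{OAI26a,OAI26b}. In view of \cite{Eckmann86}, the Bass conjecture also concerns the groups $C_G(g)/\langle g\rangle$, but only those homology classes which come from idempotents. To our knowledge, the principle that cycles made of short simplices die in high degrees originates in that work, and we do not claim it as new. We need it for arbitrary coefficient modules and in an integral form, so we give a full proof. Related ideas are Gromov's smoothing \cite{Gromov82} and the bounds for width in terms of volume of Guth \cite{Guth11} and Papasoglu \cite{Papasoglu20}. We use random partitions in the style of Miller--Peng--Xu \cite{MPX13}, a rounding argument in the style of Maurey's empirical method, and the Moser--Tardos algorithm \cite{MT10}, which Bernshteyn \cite{Bernshteyn19} has used to produce equivariant solutions of local problems.

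Section~\ref{sec:results} combines the two bounds and proves Theorems~\ref{thm:main}--\ref{thm:periodic}.

\tableofcontents

\section{Resolutions of linear height}\label{sec:heights}

In this section $\Lambda$ denotes $\Z$ or $\Q$. Chain complexes are concentrated in non-negative degrees. Tensor products are formed over $\Lambda$ and carry the diagonal action. An \emph{augmentation} of a complex $D$ of $\Lambda G$-modules is an equivariant chain map $D\to\Lambda$, not necessarily surjective.

\subsection{Height functions}

Let $G$ be finitely generated. Fix a finite symmetric generating set $S$ containing $1$. We write $|g|$ for the word length and put $d(x,y):=|x^{-1}y|$.

\begin{defn}
A \emph{$j$-simplex} of $G$ is a tuple $\sigma=(x_0,\dots,x_j)\in G^{j+1}$. Its \emph{length} is $\ell(\sigma):=\sum_{i=1}^j d(x_{i-1},x_i)$. We denote by $B(\Lambda)$ the bar resolution of $\Lambda$, which in degree $j$ is the free $\Lambda$-module on the $j$-simplices.
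\end{defn}

Length is $G$-invariant and does not increase on passing to faces.

\begin{defn}
A \emph{based complex} is a complex $D$ of free $\Lambda G$-modules together with a basis in each degree. A \emph{height function} on $D$ assigns a number $\hgt(b)\in\N$ to every basis element such that
\[ |g|+\hgt(b')\le\hgt(b) \]
whenever $gb'$ has non-zero coefficient in $\partial b$.
\end{defn}

If $D$ has finitely many basis elements, then a large multiple of the degree is a height function.

\begin{lem}\label{lem:comparison}
Let $D$ be a based complex with a height function and an augmentation $\alpha$. There is an equivariant, augmentation-preserving chain map $f\colon D\to B(\Lambda)$ such that $f(b)$ is a linear combination of simplices of length at most $\hgt(b)$ for every basis element $b$.
\end{lem}
\begin{proof}
Let $c$ be the $\Lambda$-linear operator $(x_0,\dots,x_j)\mapsto(1,x_0,\dots,x_j)$. It is a contraction of the augmented bar complex. Put $f(b):=\alpha(b)\cdot(1)$ in degree $0$ and $f(b):=c(f(\partial b))$ in positive degrees, and extend equivariantly. This defines a chain map.

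All simplices of $f(b')$ begin with $1$, so those of $f(gb')$ begin with $g$. Applying $c$ to them adds $|g|$ to the length. The claim follows by induction on the degree.
\end{proof}

\subsection{Twisting by a homologically finite complex}

Let $N$ be a complex of $\Lambda G$-modules which are free over $\Lambda$. Assume that $H_*(N)$ is a finitely generated $\Lambda$-module and that $H_0(N)=0$.

\begin{lem}\label{lem:splitting}
As a complex of $\Lambda$-modules, $N$ is the direct sum of a contractible complex and a finitely generated free complex $K$ concentrated in positive degrees.
\end{lem}
\begin{proof}
Since $\Lambda$ is a principal ideal domain, $N$ is the direct sum of the two-term complexes $I_j\hookrightarrow Z_j$ given by the boundaries and cycles in degree $j$. Choose a finitely generated direct summand $Z_j'\subseteq Z_j$ which surjects onto $H_j(N)$, taking $Z_j'=0$ if $H_j(N)=0$. Then $I_j/(I_j\cap Z_j')\cong Z_j/Z_j'$ is free. Hence $I_j=(I_j\cap Z_j')\oplus I_j''$ and $Z_j=Z_j'\oplus I_j''$ for some $I''_j$. Let $K$ be the sum of the complexes $I_j\cap Z_j'\hookrightarrow Z_j'$.
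\end{proof}

Fix such a decomposition, a homogeneous basis $\mathcal{V}$ of $K$, and a contraction of the complementary summand whose square is zero.

\begin{lem}\label{lem:twist}
For every based complex $D$ with basis $\mathcal{B}$ there are a based complex $\Phi(D)$ with basis $\mathcal{B}\times\mathcal{V}$, where $\deg(b,v)=\deg b+\deg v$, and an equivariant chain homotopy equivalence
\[ J_D\colon\Phi(D)\to D\otimes N \]
with the following properties.
\begin{enumerate}
\item\label{it:natural} If $D'\subseteq D$ is a subcomplex spanned by basis elements, then $\Phi(D')$ is a subcomplex of $\Phi(D)$, and $J_D$ restricts to $J_{D'}$.
\item\label{it:height} If $\hgt$ is a height function on $D$, then $(b,v)\mapsto\hgt(b)$ is a height function on $\Phi(D)$.
\end{enumerate}
\end{lem}
\begin{proof}
The differential of $D\otimes N$ is the sum of $\partial':=\pm\id\otimes\partial_N$ and $\delta:=\partial_D\otimes\id$. As a complex with differential $\partial'$,
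\[ D\otimes N=\bigoplus_{b\in\mathcal{B}}\ \bigoplus_{g\in G}g\cdot(b\otimes N). \]
Apply the decomposition of Lemma~\ref{lem:splitting} to each $b\otimes N$ and extend equivariantly. We obtain an equivariant deformation retraction of $(D\otimes N,\partial')$ onto
\[ \Phi(D):=\bigoplus_{b\in\mathcal{B}}\ \bigoplus_{g\in G}g\cdot(b\otimes K). \]
It consists of an inclusion $\iota$, a retraction $\rho$ and a homotopy $\kappa$ with $\iota\rho-\id=\partial'\kappa+\kappa\partial'$. All three preserve the index $(b,g)$.

The operator $\kappa\delta$ lowers the degree in $D$, so it is locally nilpotent. By the homological perturbation lemma (see \cite{Crainic04}),
\[ \partial'+\sum_{a\ge0}\rho\delta(\kappa\delta)^a\iota \]
is a differential on $\Phi(D)$, and $J_D:=\sum_{a\ge0}(\kappa\delta)^a\iota$ is a chain homotopy equivalence to $(D\otimes N,\partial'+\delta)$. Property~\eqref{it:natural} is visible from these formulas.

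For \eqref{it:height}, note that $\delta$ maps the summand with index $(b,g)$ into the summands with indices $(b',gg')$ for which $g'b'$ occurs in $\partial_D b$. So if $g(b',v')$ occurs in the differential of $(b,v)$, there is a possibly empty chain $b=b_0,\dots,b_a=b'$ and a factorization $g=g_1\cdots g_a$ such that $g_ib_i$ occurs in $\partial_Db_{i-1}$. Thus $|g|\le\sum_i|g_i|\le\hgt(b)-\hgt(b')$.
\end{proof}

\subsection{Construction of the resolution}

\begin{prop}\label{prop:resolution}
Let $G$ be a group and let $C$ be a bounded complex of finitely generated projective $\Lambda G$-modules. Assume:
\begin{enumerate}
\item $H_*(C)$ is finitely generated over $\Lambda$;
\item $C$ has a surjective augmentation $\epsilon\colon C\to\Lambda$.
\end{enumerate}
Then $G$ is finitely generated. Moreover, $\Lambda$ has a based resolution $P$ over $\Lambda G$ which is finitely generated in each degree and has a height function satisfying
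\[ \hgt(b)\le a\cdot(\deg b+1) \]
for some constant $a$ and all basis elements $b$.
\end{prop}
\begin{proof}
The complex $C\oplus C[1]$ satisfies the same assumptions and has trivial class in $K_0(\Lambda G)$. It is therefore homotopy equivalent to a bounded complex of finitely generated free modules. So we may assume that $C$ is based with a finite basis $\mathcal{C}$. Then $C$ is induced from a finitely generated subgroup, and so is the module $H_0(C)$. Since $H_0(C)$ is non-zero and finitely generated over $\Lambda$, this subgroup has finite index. Hence $G$ is finitely generated.

Let $N$ be the augmented complex of $C$, so that $N_0=\Lambda$ and $N_{j+1}=C_j$. It satisfies the assumptions of the previous subsection.

Let $D$ be a based complex with basis $\mathcal{B}$ and augmentation $\alpha$. Consider the chain map
\[ \theta_D:=(\alpha\otimes\id_N)\circ J_D\colon\Phi(D)\to N. \]
Its mapping cone is $\Lambda$ in degree $0$ and $C_j\oplus\Phi(D)_j$ in degree $j+1$. Thus it is the augmented complex of a based complex $\Psi(D)$ with basis $\mathcal{C}\sqcup(\mathcal{B}\times\mathcal{V})$ and an augmentation $\Psi(\alpha)$. The complex $\Psi(D)$ contains $C$ as a subcomplex, and the quotient is $\Phi(D)$ up to the sign of the differential. Since $J_D$ is a homotopy equivalence,
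\begin{equation}\label{eq:cone}
\cone(\Psi(\alpha))\cong\cone(\theta_D)\simeq\cone(\alpha)\otimes N.
\end{equation}

Define $P^0:=0$ and $P^{j+1}:=\Psi(P^j)$, with augmentations $\alpha_j$. By Lemma~\ref{lem:twist}\eqref{it:natural} and induction, $P^j$ is a subcomplex of $P^{j+1}$ spanned by basis elements, and the augmentations are compatible. Let $P$ be the union. We have $H_0(N)=0$, so \eqref{eq:cone} and the K\"unneth formula show that $\cone(\alpha_j)$ has no homology below degree $j$. Hence $P$ is a resolution of $\Lambda$.

The basis elements of $P$ are the tuples
\[ b=(c,v_1,\dots,v_m),\qquad c\in\mathcal{C},\quad v_i\in\mathcal{V},\quad m\ge0, \]
and $\deg b=\deg c+\sum_i\deg v_i\ge m$. In particular, there are only finitely many in each degree.

It remains to define the heights. We have $P=\Psi(P)$. Since $C$ is bounded, the component $\Phi(P)\to C$ of the differential is non-zero on only finitely many basis elements. Choose a height function $\hgt_C$ on $C$. Then choose $a\in\N$ with $a\ge\max\hgt_C$ such that $|g|+\hgt_C(c)\le a$ whenever $gc$ occurs in the image of a basis element under this component. Put
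\[ \hgt(c,v_1,\dots,v_m):=\hgt_C(c)+ma. \]
Suppose that this is a height function on $P^j$. The basis elements of $P^{j+1}$ outside $C$ have the form $(b,v)$ with $b$ in $P^j$, and $\hgt(b,v)=\hgt(b)+a$. The height inequality holds for the $\Phi(P^j)$-component of $\partial(b,v)$ by Lemma~\ref{lem:twist}\eqref{it:height}. It holds for the $C$-component by the choice of $a$. By induction, $\hgt$ is a height function on $P$, and $\hgt(b)\le a(m+1)\le a(\deg b+1)$.
\end{proof}

\section{Short simplices}\label{sec:short}

Let $G$ and $S$ be as in Section~\ref{sec:heights} and put $h:=\log\max\{|S|,3\}$. A ball of radius $r$ in $G$ has at most $e^{hr}$ elements. For an integer $k$ we set
\[ L:=\frac{\log k}{40h},\qquad R:=20hLk,\qquad \lambda:=50h,\qquad \eta:=k^{-1/2}. \]
We always assume that $k$ is so large that $L\ge1$.

\begin{defn}
A simplex is \emph{short} if its dimension is at most $k$ and its length is at most $Lk$. The short simplices span a subcomplex $B^{\sh}(\Lambda)$ of $B(\Lambda)$.
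\end{defn}

Every short simplex is a face of a short $k$-simplex, as one sees by repeating a vertex. There are at most $2^{(L+1)k}$ sequences of $k$ non-negative integers with sum at most $Lk$. Hence the number of short $k$-simplices with a given first vertex is at most
\begin{equation}\label{eq:count}
2^{(L+1)k}e^{hLk}\le e^{3hLk}.
\end{equation}

Our goal is to deform the short simplices into a complex of dimension less than $k$.

\subsection{Leaders}

Let $\Omega:=[-R,R]^G$, with the translation action of $G$. We call its elements \emph{weights}.

\begin{defn}
Let $\omega\in\Omega$, let $\sigma=(x_0,\dots,x_j)$ be a simplex, and let $z=(z_0,\dots,z_j)$ be a point of the standard simplex $\Delta^j$. The \emph{score} of $y\in G$ is
\[ s_y(z):=\omega_y-\lambda\sum_{i=0}^j z_i\,d(x_i,y). \]
We call $y$ a \emph{leader} at $z$ if $s_y(z)>\sup_{y'}s_{y'}(z)-\eta$. The weight $\omega$ is \emph{good} if there are at most $k$ leaders at every point of every short $k$-simplex.
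\end{defn}

Since $d(x_0,x_i)\le\ell(\sigma)$, we have
\begin{equation}\label{eq:decay}
s_y(z)-s_{x_0}(z)\le 2R+2\lambda\ell(\sigma)-\lambda\, d(x_0,y).
\end{equation}
So the supremum of the scores is attained, and all leaders lie within distance $2\ell(\sigma)+(2R+1)/\lambda$ of $x_0$. If $\sigma$ is short, this distance is at most $3Lk$. In this case we write $Y_\sigma$ for the ball of radius $3Lk$ about $x_0$. The leaders on $\sigma$ belong to $Y_\sigma$ and depend only on $\omega|_{Y_\sigma}$.

Choose a smooth function $\chi\colon\R\to[0,1]$ which is $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. For any simplex $\sigma$, define functions on $\Delta^j$ by
\begin{equation}\label{eq:partition}
\psi_y:=\prod_{y'\in G}\chi\Big(\frac{s_y-s_{y'}}{\eta}\Big),\qquad \phi_y:=\frac{\psi_y}{\sum_{y'}\psi_{y'}}.
\end{equation}
By \eqref{eq:decay}, $\psi_y$ vanishes identically for $y$ outside a finite set which depends only on $\sigma$. For each of the remaining $y$, all but finitely many factors are identically $1$. An element with maximal score has $\psi_y(z)=1$. Hence $(\phi_y)_{y\in G}$ is a finite partition of unity which depends smoothly on $z$ and on finitely many coordinates of $\omega$. It is compatible with faces and with simultaneous translation of $\omega$, $\sigma$ and $y$. Moreover, $\phi_y(z)\ne0$ only if $y$ is a leader at $z$.

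\subsection{The probability of a tie}

A \emph{Gumbel variable} is a real random variable with distribution function $s\mapsto\exp(-e^{-s})$.

\begin{lem}\label{lem:gumbel}
Let $Y$ be a finite set, let $(u_y)_{y\in Y}$ be real numbers, and let $(\gamma_y)_{y\in Y}$ be independent Gumbel variables. Put $s_y:=\gamma_y-u_y$. Let $m\ge1$ and $0<\delta\le\beta$. The probability that there are distinct $y_1,\dots,y_m$ with
\[ s_{y_1}\le s_{y_i}\le s_{y_1}+\delta\ \text{ for all } i\qquad\text{and}\qquad s_y\le s_{y_1}+\beta\ \text{ for all } y\in Y \]
is at most $e^{\beta m}\delta^{m-1}$.
\end{lem}
\begin{proof}
Put $w_y:=e^{-u_y}$ and $W:=\sum_yw_y$. The variable $s_y$ has distribution function $\exp(-w_ye^{-s})$ and density $w_ye^{-s}\exp(-w_ye^{-s})$. On an interval $[s,s+\delta]$, this density is at most $w_ye^{-s}\exp(-w_ye^{-s-\beta})$. Integrating over the value $s$ of $s_{y_1}$, we see that the probability for fixed $y_1,\dots,y_m$ is at most
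\[ \delta^{m-1}\prod_{i=1}^m w_{y_i}\int_\R e^{-ms}\exp(-We^{-\beta}e^{-s})\,\dd s=\delta^{m-1}\prod_{i=1}^m w_{y_i}\cdot\frac{(m-1)!\,e^{\beta m}}{W^m}. \]
The sum of $\prod_iw_{y_i}$ over all choices of $y_1$ and of the set $\{y_2,\dots,y_m\}$ is at most $W^m/(m-1)!$.
\end{proof}

We now choose a random weight. Let $(\gamma_y)_{y\in G}$ be independent Gumbel variables and put $\omega_y:=\max\{-R,\min\{\gamma_y,R\}\}$. For a short $k$-simplex $\sigma$, let $E_\sigma$ be the event that there are at least $k+1$ leaders at some point of $\sigma$. This is an open condition on $\omega|_{Y_\sigma}$.

\begin{prop}\label{prop:tie}
There is a $k_0$ depending only on $h$ such that for all $k\ge k_0$ and all short $k$-simplices $\sigma$,
\[ \mathbb{P}(E_\sigma)\le e^{-9hLk-1}. \]
\end{prop}
\begin{proof}
We have $\mathbb{P}(|\gamma_y|>R)\le2e^{-R}$. So the probability that $\omega_y\ne\gamma_y$ for some $y\in Y_\sigma$ is at most $2e^{3hLk-R}=2e^{-17hLk}$. Up to this error, we may consider the scores of the elements of $Y_\sigma$ formed with $\gamma_y$ in place of $\omega_y$.

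Use the coordinates $t_i:=z_i+\dots+z_k$ for $1\le i\le k$, which satisfy $1\ge t_1\ge\dots\ge t_k\ge0$. Then
\[ s_y(t)=\gamma_y-\lambda\, d(x_0,y)-\lambda\sum_{i=1}^k t_i\big(d(x_i,y)-d(x_{i-1},y)\big). \]
We use this formula to define $s_y(t)$ for all $t\in\R^k$. Put $\ell_i:=\max\{1,d(x_{i-1},x_i)\}$, so that $\sum_i\ell_i\le(L+1)k$.

Call $t'\in\R^k$ a \emph{rounding} of a point $t$ of the simplex if each $t_i'$ is one of the two numbers $\lfloor k\ell_it_i\rfloor/(k\ell_i)$ and $\lceil k\ell_it_i\rceil/(k\ell_i)$. The monotone sequence $(\lfloor kt_i\rfloor)_i$ takes at most $4^k$ values. Once it is fixed, there are at most $\ell_i+1$ possibilities for $t'_i$. By the inequality of arithmetic and geometric means, the set $T$ of all roundings of all points satisfies
\[ |T|\le4^k\prod_i(\ell_i+1)\le(4L+8)^k. \]

Suppose that there are $k+1$ leaders at $t$. Keep $\gamma$ fixed and choose a rounding $t'$ at random, with independent coordinates and with mean $t$. For every $y$, the difference $s_y(t')-s_y(t)$ is a sum of $k$ independent terms of mean zero, each taking values in an interval of length at most $\lambda/k$. So its absolute value is at most $\lambda$, and its variance is at most $\lambda^2/(4k)$. By Chebyshev's inequality, its absolute value exceeds $\lambda\eta$ with probability at most $1/4$.

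Hence there is a rounding $t'$ for which at least $3(k+1)/4$ of the leaders change their score by at most $\lambda\eta$. For $k\ge4$, the number $m:=\lceil k/2\rceil+1$ is at most $\min\{k,3(k+1)/4\}$. So at $t'$ there are $m$ scores which lie in an interval of length $(2\lambda+1)\eta\le3\lambda\eta$. No score at $t'$ exceeds the smallest of them by more than $\lambda+\eta+\lambda\eta\le3\lambda$.

The set $T$ does not depend on $\gamma$. We apply Lemma~\ref{lem:gumbel} with $\delta=3\lambda\eta$ and $\beta=3\lambda$ at each of its points and obtain
\[ \mathbb{P}(E_\sigma)\le2e^{-17hLk}+(4L+8)^ke^{3\lambda m}(3\lambda\eta)^{m-1}\le2e^{-17hLk}+(cL)^kk^{-k/4}, \]
where $c$ depends only on $h$. Since $e^{9hLk}=k^{9k/40}$, it follows that
\[ e^{9hLk}\,\mathbb{P}(E_\sigma)\le2e^{-8hLk}+\big(cL\,k^{-1/40}\big)^k. \]
The right-hand side tends to $0$ as $k\to\infty$.
\end{proof}

\subsection{Good weights}

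We use the following symmetric case of \cite[Theorem~1.2]{MT10}.

\begin{theorem}[Moser--Tardos]\label{thm:MT}
Consider finitely many independent random variables and finitely many events, each determined by a specified set of these variables. Let $D\ge2$. Assume that each event shares a variable with at most $D$ events, itself included, and has probability at most $1/(eD)$. Then there is an assignment of the variables for which none of the events occurs.

Moreover, start with a random assignment, and repeatedly pick an event which occurs and resample its variables. Whatever rule is used to pick the events, the expected number of times that a given event is picked is at most $1$.
\end{theorem}

\begin{prop}\label{prop:good}
Let $k\ge k_0$.
\begin{enumerate}
\item\label{it:measure} There is a $G$-invariant Borel probability measure on $\Omega$ which is concentrated on the good weights.
\item\label{it:periodic} Let $G_0$ be a normal subgroup of finite index in $G$ which contains no non-trivial element of length at most $6Lk$. Then there is a $G_0$-invariant good weight.
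\end{enumerate}
\end{prop}
\begin{proof}
Regard $E_\sigma$ as determined by the variables indexed by $Y_\sigma$. If $E_\sigma$ and $E_\tau$ share a variable, then the first vertices of $\sigma$ and $\tau$ are at distance at most $6Lk$. By \eqref{eq:count}, each event shares a variable with at most $D:=e^{9hLk}$ events. By Proposition~\ref{prop:tie}, it has probability at most $1/(eD)$.

For \eqref{it:periodic}, use one variable for each element of $G_0\backslash G$ and one event for each $G_0$-orbit of short $k$-simplices. Each ball $Y_\sigma$ injects into $G_0\backslash G$, so the events have the same probabilities as before. The bound $D$ remains valid, and Theorem~\ref{thm:MT} applies.

For \eqref{it:measure}, start with a random weight and modify it in rounds. In each round, give all events $E_\sigma$ fresh independent labels, uniformly distributed in $[0,1]$. Select those events which currently occur and whose label is smaller than the labels of all other events with which they share a variable. The selected events have disjoint sets of variables. Resample all of these variables. The law of this process is $G$-invariant.

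What happens to a given event $E_\sigma$ during the first $n$ rounds depends only on finitely many events. It therefore agrees with what happens in the same process for a sufficiently large finite family of events. The events selected in one round can be resampled one after another, so the latter process is an initial part of a procedure as in Theorem~\ref{thm:MT}. Thus the expected number of times that $E_\sigma$ is selected in the first $n$ rounds is at most $1$, for every $n$.

Almost surely, every event is therefore selected only finitely often, and every coordinate of the weight is eventually constant. Let $\omega$ be the limit. If $E_\sigma$ occurs for $\omega$, then it occurs in all sufficiently late rounds. But almost surely $E_\sigma$ has the smallest label among the events sharing a variable with it in infinitely many rounds. It would then be selected infinitely often. So $\omega$ is almost surely good, and its law is the required measure.
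\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm:vanishing}
Let $k\ge k_0$.
\begin{enumerate}
\item\label{it:rational} There is an equivariant, augmentation-preserving chain map $F\colon B(\Q)\to B(\Q)$ which vanishes on all short $k$-simplices.
\item\label{it:integral} Let $G_0$ be as in Proposition~\ref{prop:good}\eqref{it:periodic} and let $M$ be a $\Z G_0$-module. Then the restriction map
\[ H^k(G_0;M)\to H^k\big(\Hom_{G_0}(B^{\sh}(\Z),M)\big) \]
is zero.
\end{enumerate}
\end{theorem}
\begin{proof}
For a weight $\omega$ and a $j$-simplex $\sigma$, use the functions \eqref{eq:partition} to define a $j$-form on $\Delta^j$ with values in $B(\R)_j$:
\[ \Theta_j:=\sum_{y_0,\dots,y_j\in G}\phi_{y_0}\,\dd\phi_{y_1}\wedge\dots\wedge\dd\phi_{y_j}\cdot(y_0,\dots,y_j). \]
Put $F_\omega(\sigma):=\int_{\Delta^j}\Theta_j$. Define $\Theta_{j-1}$ on $\Delta^j$ by the same formula with $j$ summation indices. Since $\sum_y\phi_y=1$ and $\sum_y\dd\phi_y=0$, we have $\partial\Theta_j=\dd\Theta_{j-1}$, where $\partial$ is the differential of $B(\R)$. By Stokes' theorem and compatibility with faces, $F_\omega$ is a chain map. It preserves the augmentation and satisfies $F_{g\omega}(g\sigma)=gF_\omega(\sigma)$.

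Suppose that $\omega$ is good and that $\sigma$ is a short $k$-simplex. At an interior point $z$, the differential of the non-negative function $\phi_y$ vanishes unless $\phi_y(z)>0$. So at most $k$ of the covectors $\dd\phi_y(z)$ are non-zero. Their sum is zero, so they span a space of dimension less than $k$. Hence $\Theta_k=0$ and $F_\omega(\sigma)=0$.

For fixed $\sigma$, the chain $F_\omega(\sigma)$ depends continuously on $\omega$ and is supported in a finite set independent of $\omega$. We can therefore integrate $F_\omega$ against the measure of Proposition~\ref{prop:good}\eqref{it:measure}. The result is an equivariant, augmentation-preserving chain endomorphism of $B(\R)$ which vanishes on the short $k$-simplices. Applying a $\Q$-linear retraction $\R\to\Q$ to its coefficients proves \eqref{it:rational}.

For \eqref{it:integral}, choose a $G_0$-invariant good weight. Let $W$ be the simplicial complex whose simplices are the subsets of $G$ with at most $k$ elements and diameter at most $6Lk$. It has dimension less than $k$. An element of $G_0$ which preserves a simplex of $W$ moves a vertex $y$ by at most $6Lk$. Its conjugate by $y^{-1}$ lies in $G_0$ and has length at most $6Lk$, so it is trivial. Thus $G_0$ acts freely on $W$.

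Let $EG$ be the realization of the semi-simplicial set of all simplices of $G$, and let $E^{\sh}$ be the subcomplex of short simplices. The formula $(\sigma,z)\mapsto\sum_y\phi_y(z)\,y$ defines a $G_0$-map $E^{\sh}\to W$. There is a $G_0$-map $W\to EG$, and any two $G_0$-maps $E^{\sh}\to EG$ are equivariantly homotopic. So the inclusion $E^{\sh}\to EG$ factors up to $G_0$-homotopy through a free $G_0$-complex of dimension less than $k$. This proves \eqref{it:integral}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
The chain map $F$ of Theorem~\ref{thm:vanishing}\eqref{it:rational} induces the identity on $H_k(G;M)$ and sends the given cycle to zero.
\end{proof}

\begin{rem}
The order $k\log k$ in Theorem~\ref{thm:short} is optimal. In the wreath product of $\Z$ with a free group of rank two, $k$ distinct lamps have word length $O(\log k)$. The $k$-torus which they span is non-zero in rational homology, and its standard triangulation consists of simplices of length $O(k\log k)$. The group $\Z/2$ shows that the theorem fails with integral coefficients.
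\end{rem}

\begin{cor}\label{cor:criterion}
Let $G$ be finitely generated. Suppose that $\Lambda$ has a based resolution $P$ over $\Lambda G$ with a height function satisfying $\hgt(b)\le a(\deg b+1)$ for some constant $a$.
\begin{enumerate}
\item We have $\cd_\Q G<\infty$.
\item If $\Lambda=\Z$ and $G$ is residually finite, then $G$ has a subgroup of finite index with finite cohomological dimension.
\end{enumerate}
\end{cor}
\begin{proof}
Choose $k\ge k_0$ with $a(k+1)\le Lk$. The chain map $f\colon P\to B(\Lambda)$ of Lemma~\ref{lem:comparison} is a homotopy equivalence. It sends the subcomplex $P_{\le k}$ into $B^{\sh}(\Lambda)$.

For the first assertion, we may tensor with $\Q$ and assume $\Lambda=\Q$. Then $F\circ f\colon P\to B(\Q)$ is a homotopy equivalence which vanishes in degree $k$. So $H^k(G;M)=0$ for all $\Q G$-modules $M$, and $\cd_\Q G<k$.

If $G$ is residually finite, then it has a subgroup $G_0$ as in Proposition~\ref{prop:good}\eqref{it:periodic}. The map
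\[ H^k(G_0;M)\to H^k\big(\Hom_{G_0}(P_{\le k},M)\big) \]
is injective, and it factors through the map in Theorem~\ref{thm:vanishing}\eqref{it:integral}. So $H^k(G_0;M)=0$ for all $\Z G_0$-modules $M$, and $\cd G_0<k$.
\end{proof}

\section{Finite-dimensionality results}\label{sec:results}

We use the basic facts about cohomological dimension and finiteness conditions in \cite[Chapter~VIII]{Brown82} without further comment.

\subsection{Perfect complexes}

\begin{theorem}\label{thm:perfect}
Let $G$ be a group and let $C$ be a complex of finitely generated projective $\Q G$-modules concentrated in degrees $0,\dots,n$. Suppose that $H_*(C)$ is finite-dimensional and non-zero, with top degree $q$. Then $G$ is of type $\FP$ over $\Q$, and $\cd_\Q G\le n-q$. Moreover, there are isomorphisms of vector spaces
\begin{equation}\label{eq:kunneth}
H^j\big(\Hom_G(C,\Q G)\big)\cong\bigoplus_{i}H^{j-i}(G;\Q G)\otimes H_i(C)^*.
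\end{equation}
\end{theorem}
\begin{proof}
To show that $G$ is of type $\FP$ over $\Q$, we may split off a contractible summand and shift degrees, so that $V:=H_0(C)$ is non-zero. As $V$ is finite-dimensional, $C\otimes V^*$ is a bounded complex of finitely generated projective modules with finite-dimensional homology. Evaluation $V\otimes V^*\to\Q$ gives it a surjective augmentation. By Proposition~\ref{prop:resolution} and Corollary~\ref{cor:criterion}, $G$ is of type $\FP_\infty$ over $\Q$ and $\cd_\Q G<\infty$.

Now return to the original complex $C$. Let $P$ be a finite resolution of $\Q$ by finitely generated projective $\Q G$-modules. The map $P\otimes C\to C$ is a homotopy equivalence, so
\[ \Hom_G(C,\Q G)\simeq\Hom_G\big(P,\Hom_\Q(C,\Q G)\big). \]
Since $H_*(C)$ is finite-dimensional, the natural map $C^*\otimes\Q G\to\Hom_\Q(C,\Q G)$ is a quasi-isomorphism. Its source, with the diagonal action, is isomorphic to the same complex with $G$ acting only on $\Q G$. As $P$ is finitely generated, we obtain
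\[ \Hom_G(C,\Q G)\simeq C^*\otimes\Hom_G(P,\Q G), \]
and \eqref{eq:kunneth} follows. For a group of type $\FP$ over $\Q$, the top degree of $H^*(G;\Q G)$ is $\cd_\Q G$. Comparing top degrees in \eqref{eq:kunneth} gives $\cd_\Q G+q\le n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The rational cellular chain complex of $X$ consists of finitely generated projective $\Q G$-modules. So the first part follows from Theorem~\ref{thm:perfect}.

Suppose that $G$ is residually finite and that $H_*(X;\Z)$ is finitely generated. There are only finitely many conjugacy classes of cell stabilizers, so some normal subgroup $G_1$ of finite index acts freely on $X$. Proposition~\ref{prop:resolution} applies to the complex $C_*(X;\Z)$ of $\Z G_1$-modules. By that proposition and Corollary~\ref{cor:criterion}, $G_1$ is of type $\FP_\infty$ and has a subgroup of finite index with finite cohomological dimension. This subgroup is of type $\FP$. Finally, by Serre's construction, a group of finite virtual cohomological dimension has a finite-dimensional classifying space for proper actions; see \cite[Section~VIII.11]{Brown82} and \cite{Lueck05}.
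\end{proof}

\begin{cor}\label{cor:quotient}
Let $G$ be of type $\FP$ over $\Q$ and let $A$ be a normal subgroup. If $H_*(A;\Q)$ is finite-dimensional with top degree $q$, then $G/A$ is of type $\FP$ over $\Q$, and $\cd_\Q(G/A)\le\cd_\Q G-q$.
\end{cor}
\begin{proof}
Let $P$ be a resolution of $\Q$ of length $\cd_\Q G$ by finitely generated projective $\Q G$-modules. The complex $\Q[G/A]\otimes_{\Q G}P$ has homology $H_*(A;\Q)$. Apply Theorem~\ref{thm:perfect} to it.
\end{proof}

\subsection{Centers}

The following lemma is due to Kropholler \cite{Kropholler93}. We include the short proof.

\begin{lem}\label{lem:kropholler}
If $Q$ is a group of type $\FP_\infty$ with $\cd_\Q Q<\infty$, then there is a bound on the orders of the finite subgroups of $Q$.
\end{lem}
\begin{proof}
Let $P$ be a resolution of $\Z$ by finitely generated free $\Z Q$-modules and put $n:=\cd_\Q Q$. The cokernel $U$ of $P_{n+1}\to P_n$ is finitely presented and free over $\Z$, and $U\otimes\Q$ is projective over $\Q Q$. So the surjection $P_n\to U$ splits rationally. Clearing denominators, we find $m\ge1$ such that $m\cdot\id_U$ factors through $P_n$. Hence $m$ annihilates
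\[ \Ext^1_{\Z T}(U,M)=H^{n+1}(T;M) \]
for every subgroup $T$ and every $\Z T$-module $M$. If $T$ is finite, then by dimension shifting the Tate cohomology group $\widehat H^0(T;\Z)=\Z/|T|$ is of this form. So $|T|$ divides $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
A subgroup $\Z^r$ of $G$ has $r\le\cd_\Q G$. Choose a subgroup $A\cong\Z^r$ of $Z(G)$ with $r$ maximal. Then $Z(G)/A$ is a torsion abelian group.

The quotient of a group of type $\FP_\infty$ by a normal subgroup of type $\FP_\infty$ is of type $\FP_\infty$ \cite[Proposition~2.7]{Bieri81}. So $G/A$ is of type $\FP_\infty$. The group $G$ is of type $\FP$ over $\Q$, so $\cd_\Q(G/A)<\infty$ by Corollary~\ref{cor:quotient}. By Lemma~\ref{lem:kropholler}, the finite subgroups of $Z(G)/A$ have bounded order. Since $Z(G)/A$ is locally finite, it is finite. Thus $Z(G)$ is finitely generated of rank $r$.

Applying \cite[Proposition~2.7]{Bieri81} and Corollary~\ref{cor:quotient} to the subgroup $Z(G)$ gives the assertions about $G/Z(G)$.

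A closed aspherical manifold $M$ is homotopy equivalent to a finite complex, and $\pi_1(M)$ is torsion-free. So the center of $\pi_1(M)$ is free abelian of finite rank. By \cite{Gottlieb65}, the identity component of the space of self-maps of $M$ is aspherical with this center as its fundamental group.
\end{proof}

\subsection{Cyclic homology, duality and periodicity}

\begin{proof}[Proof of Theorem~\ref{thm:burghelea}]
We have $\cd_\Q C_G(g)\le n$, so $C_G(g)$ is of type $\FP$ over $\Q$. Corollary~\ref{cor:quotient}, applied to the central subgroup $\langle g\rangle\cong\Z$, gives the first assertion.

By \cite{Burghelea85}, $HC_j(\Q G)$ is a direct sum indexed by the conjugacy classes of $G$. The summand for an element $g$ of infinite order is $H_j(C_G(g)/\langle g\rangle;\Q)$. The assembly map is the inclusion of the summands for the elements of finite order \cite{LR06}. By the first assertion, all other summands vanish for $j\ge n$.
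\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
Choose a finite complex homotopy equivalent to $M$, and let $C$ be the rational cellular chain complex of its covering corresponding to $X$. By Theorem~\ref{thm:perfect}, $G$ is of type $\FP$ over $\Q$. By Poincar\'e duality in $M$, the left-hand side of \eqref{eq:kunneth} is $H_{n-j}(X;\Q)$. Comparing total dimensions shows that $H^*(G;\Q G)$ is one-dimensional. Comparing top degrees shows that it is concentrated in degree $n-q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
After replacing $u$ by $u^2$, we may assume $p\ge2$. Let $P$ be a resolution of $\Z$ by finitely generated free $\Z G$-modules, and represent $u$ by a chain map $P\to P[p]$. Its homotopy fiber $C$, given by $C_i=P_i\oplus P_{i-p+1}$, has homology $\Z$ in degrees $0$ and $p-1$ and is exact elsewhere.

By assumption, there is an $n\ge p$ such that $H^{n+1}(\Hom_G(C,M))=0$ for all $M$. Hence the cokernel of $C_{n+1}\to C_n$ is projective. Truncating $C$ at this cokernel gives a complex to which Proposition~\ref{prop:resolution} applies with $\Lambda=\Z$. Corollary~\ref{cor:criterion} shows that $\cd_\Q G<\infty$. If $G$ is residually finite, it also shows that the virtual cohomological dimension of $G$ is finite. If $G$ is moreover torsion-free, then $\cd G<\infty$ by Serre's theorem \cite[Theorem~VIII.3.1]{Brown82}.
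\end{proof}

\end{document}
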